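\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Unitary Brownian Motion and Yang--Mills Free Energy]{Large Deviations for Unitary Brownian Motion \\ and Yang--Mills Free Energy on a Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the full large deviation principle for the eigenvalue process of Brownian motion on $\mathrm{U}(N)$, and deduce two predictions of Gross and Matytsin on two-dimensional Yang--Mills theory. The free energy of a cylinder has a large $N$ limit for all limiting boundary distributions, given by a least action formula. The free energy of a disk, with symmetric boundary distribution $\nu$ supported in $(-\pi,\pi)$, has a third order transition at the area $\pi/\int(\pi-x)^{-1}\nu(dx)$. The transition is found by following a conserved quantity along a Loewner flow.
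\end{abstract}

\allowdisplaybreaks

\section{Introduction}

The partition function of $\mathrm{U}(N)$ Yang--Mills theory on a disk is the heat kernel of $\mathrm{U}(N)$ at the boundary holonomy, the area playing the part of time. On a cylinder it is an average of the heat kernel over a conjugacy class. Gross and Matytsin \cite{GM} predicted in 1995 that $N^{-2}$ times its logarithm converges to a least action associated with the complex Burgers equation. They also predicted that the transition found by Douglas and Kazakov \cite{DK} on the sphere persists on the disk, at a critical area depending explicitly on the boundary holonomy. The sphere, which is the disk with trivial holonomy, is well understood \cite{LM},\cite{LW}, since its character expansion has positive terms. For other holonomies the characters oscillate. Guionnet and Ma\"{\i}da \cite{GuMa} treated a variant with positive matrices in place of unitary ones, and Zelditch \cite{Ze}, who evaluated the partition function for one special holonomy, reported an apparent conflict with the prediction. Behind these questions lies the large deviation problem for the eigenvalues of unitary Brownian motion. The upper bound goes back to Cabanal-Duvillard and Guionnet \cite{CDG}. On the real line the lower bound is due to Guionnet and Zeitouni \cite{GZ}; see also \cite{Gu},\cite{GH} and, for the associated control problem, \cite{BLS}. On the circle the law of large numbers is known \cite{Bi1},\cite{CL},\cite{BP}, but to our knowledge the lower bound and the two predictions have remained open. We prove the large deviation principle in Theorem \ref{T-3.1}, the formula for the cylinder in Theorem \ref{T-4.2}, and the formula for the critical area, together with the exact order of the transition, in Theorem \ref{T-5.4}.

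In their work on two projections, Izumi and Ueda \cite{IU} read the characteristic curves of a Burgers type equation as a Loewner flow driven by the solution itself, and obtained a subordination relation from a quantity that is constant along the flow. In \S2 we show that this subordination survives a forcing term, because the forcing is subordinated by the same conformal map. This is the counterpart on the circle of the regularization by free convolution in \cite{GZ}. Its simplest instance, a dilation of the disk, is enough for \S3, and the general one gives Corollary \ref{C-4.3}. In \S5 we use an analogous chordal flow, built on Biane's subordination \cite{Bi2}. There the boundary values of the conserved quantity give the optimal path, a certificate of its optimality, and the area at which it no longer fits on the circle.

We write $\TT=\RR/2\pi\mathbb{Z}$, and $W$ for the quadratic Wasserstein distance on the set $\mathcal{P}(\TT)$ of probability measures. A {\it path} is a continuous map $\mu:[0,T]\to\mathcal{P}(\TT)$, and paths carry the uniform topology. For $V\in\mathrm{U}(N)$ let $\mu_V\in\mathcal{P}(\TT)$ be the empirical measure of its eigenangles. We give $\mathrm{U}(N)$ the bi-invariant metric $N\,\mathrm{Tr}(X^*Y)$. Let $U_t$ be the Brownian motion with generator $\Delta/2$ and $U_0=I$, and let $p_t$ be its density with respect to the Haar probability measure $dg$. The partition function of a cylinder of area $T$ is
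$$
Z_T^N(V,V'):=\int_{\mathrm{U}(N)}p_T(gV'g^*V^*)\,dg,
$$
and that of a disk is $Z^N_T(I,V')=p_T(V')$. The distribution of the free unitary Brownian motion at time $s$ \cite{Bi1} is denoted by $\lambda_s$. Finally, $\langle f,\sigma\rangle:=\int f\,d\sigma$, and the logarithmic energy of $\sigma\in\mathcal{P}(\TT)$ is
$$
E(\sigma):=-\iint\log|e^{\ii x}-e^{\ii y}|\,\sigma(dx)\sigma(dy)=\sum_{n\geq1}\frac{|\langle e^{-\ii nx},\sigma\rangle|^2}{n}\in[0,\infty].
$$

\section{Forced Burgers Equation and Its Subordination}

For a real $f\in C^\infty([0,T]\times\TT)$ put $Df(x,y):=\frac12(f'(x)-f'(y))\cot\frac{x-y}{2}$, where the prime is the space derivative and $Df(x,x):=f''(x)$. For a path $\mu$ define
\begin{gather*}
\ell_f(\mu):=\langle f_T,\mu_T\rangle-\langle f_0,\mu_0\rangle-\int_0^T\Big(\langle\partial_tf_t,\mu_t\rangle+\frac12\langle Df_t,\mu_t\otimes\mu_t\rangle\Big)dt,\\
\cS(\mu):=\sup_f\Big\{\ell_f(\mu)-\frac12\int_0^T\langle(f_t')^2,\mu_t\rangle\,dt\Big\}.
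\end{gather*}
As a supremum of continuous functions, $\cS$ is lower semicontinuous. Call a real $k\in L^2(\mu_t\,dt)$ a {\it control} of $\mu$ if $\ell_f(\mu)=\int_0^T\langle f'_tk_t,\mu_t\rangle\,dt$ for all $f$. By the Riesz representation theorem $\cS(\mu)$ is the minimum of $\frac12\Vert k\Vert_{L^2(\mu_tdt)}^2$ over all controls, and is infinite if there is none.

Let $k$ be a control. For $\zeta$ in the unit disk $\mathbb{D}$ set
$$
L(t,\zeta):=\int\frac{e^{\ii x}+\zeta}{e^{\ii x}-\zeta}\,\mu_t(dx),\qquad K(t,\zeta):=\int\frac{e^{\ii x}+\zeta}{e^{\ii x}-\zeta}\,k_t(x)\,\mu_t(dx).
$$
Write $c_n=\langle e^{-\ii nx},\mu_t\rangle$. Testing against $e^{-\ii nx}$, $n\geq1$, gives
$$
\dot c_n=-\frac n2\Big(c_n+\sum_{j=1}^{n-1}c_jc_{n-j}\Big)-\ii n\,\langle e^{-\ii nx}k_t,\mu_t\rangle .
$$
Since trigonometric polynomials are dense, $k$ is a control if and only if $L$ is absolutely continuous in $t$ and
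\begin{equation}\label{Eq-2.1}
\frac{\partial L}{\partial t}+\zeta\frac{\partial}{\partial\zeta}\Big[\frac{L^2}{4}+\ii K\Big]=0\quad\text{for a.e.~$t$.}
\end{equation}
When $K=0$, the characteristic equation $\dot g=gL(t,g)/2$ is a radial Loewner equation, and $L$ is constant along its solutions. We use the following consequence (\cite[Corollary 3.2]{IU} for symmetric measures, \cite{Zh} in general). If $L_\sigma$ is the above transform of $\sigma\in\mathcal{P}(\TT)$ and $s\geq0$, then $\zeta\mapsto\zeta e^{sL_\sigma(\zeta)/2}$ maps a subdomain of $\mathbb{D}$ containing $0$ conformally onto $\mathbb{D}$, and $L_\sigma$ composed with the inverse map is $L_{\sigma\boxtimes\lambda_s}$.

We now apply this to each $\mu_t$ separately. Fix $s\geq0$ and $0<r<1$, and let $f_t(\zeta)$ be the value of the inverse map at $r\zeta$, so that
\begin{equation}\label{Eq-2.2}
f_t(\zeta)\,e^{sL(t,f_t(\zeta))/2}=r\zeta,\qquad|f_t(\zeta)|\leq r|\zeta|.
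\end{equation}
Put $\tilde L:=L(t,f_t(\zeta))$ and $\tilde K:=K(t,f_t(\zeta))$. Both are holomorphic in $|\zeta|<1/r$. The function $\tilde L$ is the transform of
$$
\mu^{s,r}_t:=(\mu_t\boxtimes\lambda_s)*P_r,
$$
where $P_r$ is the Poisson kernel. By conformality $J:=1+\frac s2f_t\,L'(t,f_t)$ does not vanish, so $f_t$ is absolutely continuous in $t$ by the implicit function theorem. Differentiating \eqref{Eq-2.2} we find $\zeta f_t'=f_t/J$ and $\partial_tf_t=-\frac s2f_t\,(\partial_tL)(t,f_t)/J$. It follows that
$$
\frac{\partial\tilde L}{\partial t}+\zeta\frac{\partial}{\partial\zeta}\Big[\frac{\tilde L^2}{4}+\ii\tilde K\Big]=\frac1J\Big(\frac{\partial L}{\partial t}+\zeta\frac{\partial}{\partial\zeta}\Big[\frac{L^2}{4}+\ii K\Big]\Big)(t,f_t(\zeta))=0 .
$$
Thus the natural candidate for a control of $\mu^{s,r}$ is
\begin{equation}\label{Eq-2.3}
\tilde k_t(x):=\frac{\re K(t,f_t(e^{\ii x}))}{\re L(t,f_t(e^{\ii x}))},
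\end{equation}
and only its norm remains to be estimated. Let $\Pi_t$ be the Poisson integral of $k_t^2\mu_t$. The Cauchy--Schwarz inequality gives $(\re K)^2\leq\Pi_t\re L$ on $\mathbb{D}$. Since $\Pi_t\circ f_t$ is harmonic and $f_t(0)=0$, we obtain, as in Littlewood's subordination principle,
\begin{equation}\label{Eq-2.4}
\langle\tilde k_t^2,\mu_t^{s,r}\rangle\leq\frac1{2\pi}\int_{\TT}\Pi_t(f_t(e^{\ii x}))\,dx=\Pi_t(0)=\langle k_t^2,\mu_t\rangle .
\end{equation}
With $P_1:=\delta_0$, lower semicontinuity extends the resulting inequality to $r=1$. We have proved the following.

\begin{proposition}\label{P-2.1}
For every path $\mu$, every $s\geq0$ and $0<r\leq1$ one has $\cS(\mu^{s,r})\leq\cS(\mu)$. If $r<1$ and $k$ is a control of $\mu$, then \eqref{Eq-2.3} is a control of $\mu^{s,r}$ and satisfies \eqref{Eq-2.4}.
\end{proposition}

Next we express $\cS$ through an action. Suppose that $\mu_t=\rho_t\,dx$ for a.e.~$t$. Call $m\in L^1([0,T]\times\TT)$ a {\it flux} of $\mu$ if
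\begin{equation}\label{Eq-2.5}
\langle f_T,\mu_T\rangle-\langle f_0,\mu_0\rangle=\iint(\rho\,\partial_tf+mf')\,dx\,dt\quad\text{for all smooth $f$.}
\end{equation}
Put
$$
\cA(\rho,m):=\iint\Big(\frac{m^2}{2\rho}+\frac{\pi^2}{6}\rho^3\Big)dx\,dt,
$$
where $m^2/0$ is $0$ for $m=0$ and $\infty$ otherwise. The integrand is convex and lower semicontinuous. Let $\cA(\mu)$ be the infimum of $\cA(\rho,m)$ over all fluxes, and $\infty$ if there is no density or no flux. On the line this functional is Matytsin's action \cite{Gu}. The proof below differentiates the energy after Poisson smoothing, as in \cite[Proposition 10.8]{Vo} and \cite[Lemma 4.4]{IU}.

\begin{proposition}\label{P-2.2}
Every path satisfies $\cS(\mu)+\frac12E(\mu_0)=\cA(\mu)+\frac12E(\mu_T)-\frac{T}{24}$, where both sides may be $+\infty$.
\end{proposition}
\begin{proof}
Consider first $\mu^{0,r}$ with $r<1$. Its density $\rho$ is smooth in $x$, and is bounded above and away from zero. Let $\cH\rho(x):=\frac12\,\mathrm{PV}\!\int\cot\frac{x-y}{2}\,\rho(y)\,dy$, so that $\tilde L(t,e^{\ii x})=2\pi\rho+2\ii\,\cH\rho$. Since $\frac12\langle Df,\rho\otimes\rho\rangle=\int f'\rho\,\cH\rho$, the formula $m=\rho\,(\cH\rho+k)$ is a bijection between controls and fluxes of finite action. The mean of $\re\tilde L^3$ over the circle is $1$, which reads
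$$
\int\rho\,(\cH\rho)^2\,dx=\frac{\pi^2}{3}\int\rho^3\,dx-\frac1{12}.
$$
The Fourier coefficients of $\rho$ decay geometrically, so termwise differentiation gives $\frac{d}{dt}E(\mu^{0,r}_t)=-2\int m\,\cH\rho\,dx$. Expanding $\frac12k^2\rho=(m-\rho\,\cH\rho)^2/2\rho$, integrating, and taking the infimum, we get the identity for $\mu^{0,r}$.

Now let $r\nearrow1$. The energies increase to those of $\mu_0$ and $\mu_T$. By Proposition \ref{P-2.1} and lower semicontinuity, $\cS(\mu^{0,r})\to\cS(\mu)$. Jensen's inequality gives $\cA(\mu^{0,r})\leq\cA(\mu)$. Conversely, if the actions stay bounded along a sequence $r\nearrow1$, then the densities are bounded in $L^3$, and nearly optimal fluxes are bounded in $L^{3/2}$ by H\"older's inequality. Their weak limits satisfy \eqref{Eq-2.5}, and convexity yields $\cA(\mu)\leq\liminf\cA(\mu^{0,r})$.
\end{proof}

\section{Large Deviations of the Spectral Measure of $U_t$}

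Let $V\in\mathrm{U}(N)$ have distinct eigenvalues. The eigenangles of $U_tV$ never collide, and their continuous lifts solve Dyson's equation
\begin{equation}\label{Eq-3.1}
dx_i=\frac{dB_i}{\sqrt N}+b_i(x)\,dt,\qquad b_i(x):=\frac1{2N}\sum_{j\neq i}\cot\frac{x_i-x_j}{2},
\end{equation}
in the convex set $\mathcal{C}_N:=\{x_1<\dots<x_N<x_1+2\pi\}$, with independent standard Brownian motions $B_i$ (see \cite{Dy},\cite{CL}). The drift is the gradient of the concave function $N^{-1}\sum_{i<j}\log\sin\frac{x_j-x_i}{2}$. Hence
\begin{equation}\label{Eq-3.2}
\sum_i(x_i-y_i)(b_i(x)-b_i(y))\leq0,\qquad x,y\in\mathcal{C}_N.
\end{equation}
Couplings based on this monotonicity are a familiar tool for Dyson's equation; compare \cite{GH}. We use one below to compare \eqref{Eq-3.1} with the quantiles of a smooth path.

\begin{lemma}\label{L-3.0}
Let $\rho$ be a smooth positive probability density on $\TT$, and let $y\in\mathcal{C}_N$ divide the circle into $N$ arcs of mass $1/N$. Then $|b_i(y)-\cH\rho(y_i)|\leq C/N$, where $C$ depends only on $\min\rho$ and $\Vert\rho\Vert_{C^3}$.
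\end{lemma}
\begin{proof}
Define $Y:\RR\to\RR$ by $\int_{y_i}^{Y(q)}\rho\,dx=q$. The poles cancel in the $1$-periodic function
$$
\Theta(q):=\frac12\cot\frac{Y(0)-Y(q)}{2}+\frac{\pi}{Y'(0)}\cot\pi q,
$$
so its $C^1$ norm is bounded in terms of the stated quantities. Since $\cot\pi q$ is odd, $\int_0^1\Theta\,dq=\cH\rho(y_i)$ and $N^{-1}\sum_{j=1}^{N-1}\Theta(j/N)=b_i(y)$.
\end{proof}

\begin{theorem}\label{T-3.1}
Let $V_N\in\mathrm{U}(N)$ satisfy $\mu_{V_N}\to\sigma$. Then the random path $\mu^N:=(\mu_{U_tV_N})_{0\leq t\leq T}$ satisfies the large deviation principle at speed $N^2$ with the good rate function equal to $\cS(\mu)$ if $\mu_0=\sigma$, and to $+\infty$ otherwise. In particular $\mu_{U_TV_N}$ satisfies it with the good rate function
$$
I_T(\nu\,|\,\sigma):=\inf\{\cS(\mu)\,|\,\mu_0=\sigma,\ \mu_T=\nu\}.
$$
\end{theorem}
\begin{proof}
By the Hoffman--Wielandt inequality, changing $V_N$ by $1/N$ in operator norm changes $\mu^N$ by $O(1/N)$, uniformly in time. So we may assume that $V_N$ has distinct eigenvalues.

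The upper bound is the argument of \cite{CDG}. By It\^o's formula, $\ell_f(\mu^N)$ is the terminal value of a martingale starting at $0$ with bracket $N^{-2}\int\langle(f'_t)^2,\mu^N_t\rangle\,dt$. Therefore
$$
\mathbb{E}\exp N^2\Big(\ell_f(\mu^N)-\frac12\int_0^T\langle(f_t')^2,\mu^N_t\rangle\,dt\Big)=1 .
$$
Chebyshev's inequality gives the upper bound on small balls, and hence on compact sets. Moreover, the real and imaginary parts of the $n$th Fourier coefficient of $\mu^N_t$ have drift at most $n^2/2$, and martingale parts whose brackets grow at rate at most $n^2/N^2$. So the probability that one of them oscillates by more than $\varepsilon$ on some interval of length $\eta$ is at most $C\eta^{-1}\exp(-N^2\varepsilon^2/Cn^2\eta)$, for all $\eta$ small in terms of $n,\varepsilon$. The Arzel\`a--Ascoli theorem now gives exponential tightness, and the upper bound holds for closed sets.

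For the lower bound let $\mu_0=\sigma$, $\cS(\mu)<\infty$ and $\varepsilon>0$, and take a control $k$ of minimal norm. Choose $\theta$ which is not an atom of $\sigma$, and take $x(0)$ in \eqref{Eq-3.1} with entries in $[\theta,\theta+2\pi)$. As $r\nearrow1$ we have $\mu^{0,r}\to\mu$ uniformly, and $\sigma*P_r\to\sigma$ as measures on the interval $[\theta,\theta+2\pi]$. Fix $r<1$ so that both distances are less than $\varepsilon$, the second one in the quadratic Wasserstein metric of the interval.

Let $\rho_t$ be the density of $\mu_t^{0,r}$, let $\tilde k$ be the control \eqref{Eq-2.3}, and put $u:=\cH\rho+\tilde k$. Here $f_t(\zeta)=r\zeta$. Hence $\min\rho_t$ is bounded below and $\Vert\rho_t\Vert_{C^3}$ is bounded above, uniformly in $t$, while
$$
\Vert\tilde k_t\Vert_{C^1}\leq C\langle k_t^2,\mu_t\rangle^{1/2}\in L^2(0,T).
$$
So the equation $\dot y=u(t,y)$ has a flow, and this flow transports $\rho_0$ to $\rho_t$. Let $y(0)\in\mathcal{C}_N$ be the points dividing $\rho_0$ into equal masses, with $y_1(0)=\theta$, and move them by the flow. Then $y(t)$ divides $\rho_t$ into equal masses for all $t$. By Lemma \ref{L-3.0} the deterministic functions
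$$
a_i(t):=\dot y_i(t)-b_i(y(t))
$$
equal $\tilde k_t(y_i(t))+O(1/N)$. By dominated convergence and \eqref{Eq-2.4},
\begin{equation}\label{Eq-3.3}
\lim_{N\to\infty}\frac1{2N}\sum_i\int_0^Ta_i^2\,dt=\frac12\int_0^T\langle\tilde k_t^2,\mu^{0,r}_t\rangle\,dt\leq\cS(\mu).
\end{equation}

Let $\mathbb{Q}$ be the Cameron--Martin shift of $\mathbb{P}$ under which $\tilde B_i:=B_i-\sqrt N\int_0^{\cdot}a_i\,dt$ are Brownian motions. Under $\mathbb{Q}$ the variable $\log(d\mathbb{Q}/d\mathbb{P})$ is Gaussian with mean $\frac N2\sum_i\int a_i^2\,dt$ and variance $O(N^2)$. Moreover
$$
d(x_i-y_i)=N^{-1/2}d\tilde B_i+(b_i(x)-b_i(y))\,dt .
$$
Put $R_t:=N^{-1}\sum_i(x_i(t)-y_i(t))^2$. By \eqref{Eq-3.2}, $R_t\leq R_0+T/N+M_t$, where $M$ is a local martingale with bracket $4N^{-2}\int_0^tR$. Increasing rearrangement is the optimal coupling on an interval, so $\lim_NR_0<\varepsilon^2$. Stopping $M$ when $R$ first reaches $4\varepsilon^2$, we see that $\mathbb{Q}(\sup_tR_t<4\varepsilon^2)\to1$. The empirical measure of $y(t)$ is within $O(1/N)$ of $\mu_t^{0,r}$. Together with \eqref{Eq-3.3} this shows that the event
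$$
\Big\{\sup_tW(\mu_t^N,\mu_t)<4\varepsilon\Big\}\cap\Big\{\log\frac{d\mathbb{Q}}{d\mathbb{P}}\leq N^2(\cS(\mu)+\varepsilon)\Big\}
$$
has $\mathbb{Q}$-probability tending to $1$. Its $\mathbb{P}$-probability is therefore at least $\frac12e^{-N^2(\cS(\mu)+\varepsilon)}$ for large $N$, which proves the lower bound. The rate function is good by exponential tightness, and the last assertion is the contraction principle.
\end{proof}

\section{Free Energy of a Cylinder}

A large deviation principle controls averages of $Z^N_T$ over neighborhoods. To reach its individual values we need an estimate of the kind found by Hamilton \cite{Ha}, which we derive from Wang's inequality \cite{Wa}. The latter says that on a compact manifold with nonnegative Ricci curvature and distance $d$,
\begin{equation}\label{Eq-4.1}
\big(e^{s\Delta/2}h\big)(g)^\alpha\leq\big(e^{s\Delta/2}h^\alpha\big)(g')\,\exp\frac{\alpha\,d(g,g')^2}{2(\alpha-1)s}
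\end{equation}
for all bounded $h\geq0$, $\alpha>1$ and $s>0$.

\begin{lemma}\label{L-4.1}
The function $N^{-2}\log Z_T^N(V,V')$ is symmetric, is bounded by $5\pi^2/T$ in absolute value, and is $(6\pi/T)$-Lipschitz with respect to $W$ as a function of each of $\mu_V$ and $\mu_{V'}$.
\end{lemma}
\begin{proof}
Symmetry holds because $p_T$ is central and $p_T(g)=p_T(g^*)$. The group has nonnegative Ricci curvature and diameter $\pi N$. Use \eqref{Eq-4.1} with $\alpha=2$ and $s=T/4$, and integrate over $g'$. This gives $(e^{s\Delta/2}h)(g)^2\leq M\Vert h\Vert_2^2$ with $M:=e^{4\pi^2N^2/T}$. Hence $p_{T/2}\leq\Vert p_{T/4}\Vert_2^2\leq M$, and so $Z^N_{T/2}\leq M$.

Fix $V$ and put $w:=\log(M/Z_T^N(V,\cdot))\geq0$. Apply \eqref{Eq-4.1} with $s=T/2$ to $h=Z^N_{T/2}(V,\cdot)/M$, and use $h^\alpha\leq h$. We get
$$
w(g')\leq\alpha w(g)+\frac{\alpha\,d(g,g')^2}{(\alpha-1)T}.
$$
Optimizing over $\alpha$ shows that $\sqrt w$ is $T^{-1/2}$-Lipschitz. Since $Z_T^N(V,\cdot)$ has integral $1$, we have $w\leq\log M$ at some point, and thus $\sqrt w\leq3\pi N/\sqrt T$ everywhere. The asserted bound follows, and $w$ is $(6\pi N/T)$-Lipschitz. Finally, $w$ is a class function, and the conjugacy classes of $g,g'$ are at distance at most $N\,W(\mu_g,\mu_{g'})$, as one sees by matching eigenvalues.
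\end{proof}

Write $\cA_T(\sigma,\nu)$ for the infimum of $\cA(\mu)$ over all paths from $\sigma$ to $\nu$ in time $T$.

\begin{theorem}\label{T-4.2}
Let $\sigma,\nu\in\mathcal{P}(\TT)$ be arbitrary, and let $\mu_{V_N}\to\sigma$ and $\mu_{V_N'}\to\nu$. Then
$$
F_T(\sigma,\nu):=\lim_{N\to\infty}\frac1{N^2}\log Z_T^N(V_N,V_N')
$$
exists and depends only on $(T,\sigma,\nu)$. It is finite and jointly continuous, and $I_T(\nu\,|\,\sigma)=E(\nu)-F_T(\sigma,\nu)$. On the dense set of pairs with $E(\sigma),E(\nu)<\infty$ it is given by
\begin{equation}\label{Eq-4.2}
F_T(\sigma,\nu)=-\cA_T(\sigma,\nu)+\frac{E(\sigma)+E(\nu)}{2}+\frac{T}{24}.
\end{equation}
\end{theorem}
\begin{proof}
Let $B_\delta$ be the ball of radius $\delta$ around $\nu$. Then
$$
\mathbb{P}(\mu_{U_TV_N}\in B_\delta)=\int_{\{\mu_g\in B_\delta\}}Z_T^N(V_N,g)\,dg .
$$
By Lemma \ref{L-4.1}, for large $N$ the integrand equals $Z^N_T(V_N,V_N')$ up to a factor $e^{\pm12\pi\delta N^2/T}$. Under the Haar measure, $\mu_g$ satisfies the large deviation principle at speed $N^2$ with rate function $E$, by a theorem of Hiai and Petz \cite{HP}. Let $N\to\infty$ and then $\delta\to0$, and use Theorem \ref{T-3.1}. If $E(\nu)<\infty$, we find that the limit exists and equals $E(\nu)-I_T(\nu\,|\,\sigma)$. If $E(\nu)=\infty$, the bound in Lemma \ref{L-4.1} gives $I_T(\nu\,|\,\sigma)=\infty$. Measures of finite energy are dense, so the Lipschitz estimate gives the existence of the limit for every $\nu$. The limit inherits the bounds of Lemma \ref{L-4.1}.

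Formula \eqref{Eq-4.2} now follows from Proposition \ref{P-2.2}. Rescaling time gives $\cA_{T'}\leq\max\{T/T',T'/T\}\cA_T$, so the right-hand side of \eqref{Eq-4.2} is continuous in $T$. Since the Lipschitz constant $6\pi/T$ is locally bounded, joint continuity holds everywhere.
\end{proof}

When the initial measure has infinite energy, as it does for the disk, the rate function is still a monotone limit of actions.

\begin{corollary}\label{C-4.3}
For all $\sigma,\nu\in\mathcal{P}(\TT)$ the quantity
$$
\cA_T(\sigma\boxtimes\lambda_s,\nu\boxtimes\lambda_s)+\frac{E(\nu\boxtimes\lambda_s)-E(\sigma\boxtimes\lambda_s)}{2}-\frac T{24}
$$
is finite for $s>0$ and increases to $I_T(\nu\,|\,\sigma)$ as $s\searrow0$.
\end{corollary}
\begin{proof}
Both measures have bounded densities \cite[Corollary 1.7]{Vo}, so the quantity equals $I_T(\nu\boxtimes\lambda_s\,|\,\sigma\boxtimes\lambda_s)$ and is finite. By Proposition \ref{P-2.1} with $r=1$ and the semigroup property of $\lambda_s$, it is nonincreasing in $s\geq0$. It converges to its value at $s=0$ because $E(\nu)-F_T(\sigma,\nu)$ is jointly lower semicontinuous.
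\end{proof}

\section{Loewner Flow and Phase Transition on a Disk}

From now on $\nu$ is a symmetric probability measure on $\RR$ with $b:=\max\operatorname{supp}\nu<\pi$. Measures on $[-\pi,\pi]$ are also regarded as measures on $\TT$. Let $G(\omega):=\int(\omega-x)^{-1}\nu(dx)$. We will compare $F_T(\delta_0,\nu)$ with
$$
F^0_T(\nu):=-\frac1{2T}\int x^2\,\nu(dx)+\frac12\iint\log\frac{x-y}{2\sin\frac{x-y}{2}}\,\nu(dx)\nu(dy)-\frac12\log T+\frac34+\frac T{24},
$$
which is real analytic in $T>0$.

We first construct a path from $\delta_0$ to $\nu$ on the real line. For $0<t<T$ let $\nu_t$ be the distribution of $\frac tTX+\sqrt{t(T-t)/T}\,S$, where $X$ has distribution $\nu$ and $S$ is a standard semicircular element free from $X$. Let $G_t$ be its Cauchy transform. Then $\nu_t$ is the dilation by $t/T$ of $\nu\boxplus\gamma_v$, where $\gamma_v$ is the semicircle law of variance $v:=T(T-t)/t$. Biane \cite{Bi2} proved that $\omega\mapsto\omega+vG(\omega)$ maps
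$$
\Omega_t:=\Big\{\omega\in\mathbb{C}^+\,\Big|\,v\int|\omega-x|^{-2}\,\nu(dx)<1\Big\}
$$
conformally onto the upper half-plane $\mathbb{C}^+$, and that the Cauchy transform of $\nu\boxplus\gamma_v$ takes the value $G(\omega)$ at the image point. Set
$$
z_t(\omega):=\frac tT\,\omega+(T-t)G(\omega),\qquad H(t,z):=\frac zt-G_t(z),\qquad h(\omega):=\frac\omega T-G(\omega).
$$
Then $z_t:\Omega_t\to\mathbb{C}^+$ is conformal and $G_t(z_t(\omega))=\frac TtG(\omega)$. Hence
\begin{equation}\label{Eq-5.1}
\frac{\partial z_t(\omega)}{\partial t}=H(t,z_t(\omega))=h(\omega),\qquad\omega\in\Omega_t .
\end{equation}
Apart from the dilation term $z/t$, the first equality is the chordal Loewner equation driven by $\nu_t$, run backwards from time $T$. The second says that $H$ is conserved along this flow, in the same way as the function $H$ of \cite[\S3]{IU}. Differentiating it in $t$ gives $\partial_tH+H\partial_zH=0$ on $(0,T)\times\mathbb{C}^+$.

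We need $H$ on the real axis, so we recall the H\"older estimate of \cite{Bi2}. Let $\omega,\omega'\in\Omega_t$, and write $\xi=(\omega-x)^{-1}$, $\xi'=(\omega'-x)^{-1}$ and $\kappa=|G(\omega)-G(\omega')|$. The definition of $\Omega_t$ gives $|G(\omega)|\leq v^{-1/2}$ and $\kappa\leq|\omega-\omega'|/v$, as well as
$$
\re\Big(1-v\int\xi\xi'\,d\nu\Big)\geq\frac v2\int|\xi-\overline{\xi'}|^2\,d\nu\geq\frac v2\big|G(\omega)-\overline{G(\omega')}\big|^2\geq\frac v2\,\kappa^2 .
$$
The last step holds since both values of $G$ lie in the lower half-plane. Therefore $|\omega+vG(\omega)-\omega'-vG(\omega')|\geq v^2\kappa^3/2$. So $G_t$ is $\frac13$-H\"older continuous, locally uniformly in $t$, and $H$ extends continuously to $(0,T)\times\overline{\mathbb{C}^+}$. On the real axis write
$$
H=u_*+\ii\pi\rho_*,
$$
so that $\rho_*(t,\cdot)$ is the density of $\nu_t$. The form $H\,dz-\frac12H^2\,dt$ is closed, and thus has a primitive which is $C^1$ up to the real axis. The imaginary part of the primitive shows that $\partial_t\rho_*+\partial_x(\rho_*u_*)=0$ weakly. Let $\varphi$ be its real part on the real axis. By the symmetry of $\nu$, the function $u_*$ is odd in $x$. We record these facts.

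\begin{proposition}\label{P-5.1}
The functions $\rho_*$ and $u_*$ are continuous on $(0,T)\times\RR$, and $m_*:=\rho_*u_*$ is a flux of $\rho_*$ on the line. There is $\varphi\in C^1((0,T)\times\RR)$, even in $x$, such that
$$
\partial_x\varphi=u_*,\qquad\partial_t\varphi=\tfrac12(\pi^2\rho_*^2-u_*^2).
$$
\end{proposition}

The support of $\nu_t$ lies in $|x|\leq tb/T+2\sqrt{t(T-t)/T}$. Take $s$ so close to $0$, and $s'$ so close to $T$, that $\nu_s$ and $\nu_{s'}$ are supported in $(-\pi,\pi)$. Consider a path on $\TT$ from $\nu_s$ to $\nu_{s'}$ during the time interval $[s,s']$, with density $\rho$ and a flux $m$ of finite action. Regard $\rho,m$ as functions on $(-\pi,\pi)$, extend them by zero to $\RR$, and put
$$
\Gamma:=\frac{(m-\rho u_*)^2}{2\rho}+\frac{\pi^2}{6}(\rho-\rho_*)^2(\rho+2\rho_*)\geq0 .
$$
Let $\Delta(s,s')$ be the infimum of $\int_s^{s'}\!\int_\RR\Gamma\,dx\,dt$ over all such pairs $(\rho,m)$.

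\begin{lemma}\label{L-5.2}
As $s\searrow0$ and $s'\nearrow T$, one has $\Delta(s,s')\to F^0_T(\nu)-F_T(\delta_0,\nu)$.
\end{lemma}
\begin{proof}
By Proposition \ref{P-5.1} we have the pointwise identity
$$
\frac{m^2}{2\rho}+\frac{\pi^2}{6}\rho^3=\Gamma+\rho\,\partial_t\varphi+m\,\partial_x\varphi-\frac{\pi^2}{3}\rho_*^3 .
$$
Since $\varphi$ is even, its restriction to $[-\pi,\pi]$ is a Lipschitz function on $[s,s']\times\TT$, of class $C^1$ off $x=\pi$. By mollification it may be used in \eqref{Eq-2.5}. So the integral of $\rho\,\partial_t\varphi+m\,\partial_x\varphi$ is $\langle\varphi_{s'},\nu_{s'}\rangle-\langle\varphi_s,\nu_s\rangle$. The same holds for the pair $(\rho_*,m_*)$ on the line, for which $\Gamma=0$. Writing $\cA_*$ for the action of that pair on $[s,s']\times\RR$, we conclude that
\begin{equation}\label{Eq-5.2}
\cA_{s'-s}(\nu_s,\nu_{s'})=\cA_*+\Delta(s,s').
\end{equation}

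To compute $\cA_*$, put $Q(t):=\int x^2\,d\nu_t$ and $\Sigma(t):=\iint\log|x-y|\,d\nu_t\,d\nu_t$. The continuity equation gives
$$
\dot Q=2\int x\,m_*\,dx,\qquad\dot\Sigma=2\int m_*\re G_t\,dx .
$$
For the second formula, write $\Sigma(t)-\Sigma(t')$ as the integral against $\nu_t-\nu_{t'}$ of the sum of the two logarithmic potentials. That sum is $C^1$ with derivative $\re(G_t+G_{t'})$, which is jointly continuous. Next, $\int_\RR G_t^3\,dx=0$ gives $\int\rho_*(\re G_t)^2=\frac{\pi^2}3\int\rho_*^3$, and symmetrization gives $\int x\rho_*\re G_t=\frac12$. As $u_*=x/t-\re G_t$, we obtain two expressions for the same integral:
$$
\int\rho_*u_*^2\,dx=\frac{\dot Q}{2t}-\frac{\dot\Sigma}{2}=\frac{Q}{t^2}-\frac1t+\frac{\pi^2}{3}\int\rho_*^3\,dx .
$$
It follows that
$$
\cA_*=\Big[\frac{Q(t)}{2t}-\frac{\Sigma(t)}2+\frac{\log t}{2}\Big]_{t=s}^{t=s'}.
$$
Let $\Lambda(t):=\Sigma(t)+E(\nu_t)$, which is the double integral appearing in $F^0_T$, taken with respect to $\nu_t$. From \eqref{Eq-4.2} and \eqref{Eq-5.2} we get
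\begin{align*}
F_{s'-s}(\nu_s,\nu_{s'})+\Delta(s,s')={}&-\frac{Q(s')}{2s'}+\frac{\Lambda(s')}{2}-\frac{\log s'}{2}+\frac{s'-s}{24}\\
&+\frac{Q(s)}{2s}+\frac{\Lambda(s)}{2}-\Sigma(s)+\frac{\log s}{2}.
\end{align*}
As $s\searrow0$, the dilation of $\nu_s$ by $s^{-1/2}$ converges to $\gamma_1$ with uniformly bounded densities and supports. Hence $Q(s)/s\to1$, $\Lambda(s)\to0$ and $\Sigma(s)-\frac12\log s\to-\frac14$, so the second line tends to $\frac34$. The whole right-hand side thus tends to $F_T^0(\nu)$. The first term on the left tends to $F_T(\delta_0,\nu)$ by the continuity in Theorem \ref{T-4.2}.
\end{proof}

It remains to decide when $\nu_t$ stays in $[-\pi,\pi]$. Define
$$
T_c:=\frac{\pi}{G(\pi)}=\pi\Big(\int\frac{\nu(dx)}{\pi-x}\Big)^{-1},\qquad e(t):=\inf_{\omega>b}z_t(\omega).
$$
As an infimum of affine functions, $e$ is concave. The function $h$ is strictly increasing on $(b,\infty)$. For $T\geq T_c$ it has a unique zero $\omega_*\geq\pi$ there, and we let $t_*\in(0,T)$ be the solution of $t/T+(T-t)G'(\omega_*)=0$. We write $A\asymp B$ when the ratio is bounded above and below by positive constants.

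\begin{lemma}\label{L-5.3}
The measure $\nu_t$ is supported in $[-e(t),e(t)]$. If $T\leq T_c$, then $e(t)\leq\pi$ for all $t$. If $T\geq T_c$, then $\max e=e(t_*)=\omega_*$, and for $|t-t_*|$ and $d\geq0$ small enough,
\begin{gather*}
\omega_*-e(t)\asymp(t-t_*)^2,\qquad|e'(t)|\leq C|t-t_*|,\\
\rho_*(t,e(t)-d)\asymp\sqrt d,\qquad|u_*(t,e(t)-d)|\leq C\big(|t-t_*|+\sqrt d\,\big).
\end{gather*}
These estimates are uniform for $T$ in compact subsets of $[T_c,\infty)$, and on such sets $\omega_*-\pi\asymp T-T_c$.
\end{lemma}
\begin{proof}
Suppose that $\omega$ is either real with $\omega>b$ and $z_t'(\omega)>0$, or lies in $\mathbb{C}^+$ with $z_t(\omega)$ real. In both cases $v\int|\omega-x|^{-2}d\nu\leq1$, so $\omega+\ii\varepsilon\in\Omega_t$ for all $\varepsilon>0$. By continuity, \eqref{Eq-5.1} then gives $H(t,z_t(\omega))=h(\omega)$.

The function $z_t$ is strictly convex on $(b,\infty)$ and tends to $\infty$. So the points $z_t(\omega)$ of the first kind fill $(e(t),\infty)$. There $H$ is real and $\rho_*$ vanishes, which proves the first assertion by symmetry. If $T\leq T_c$, then
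$$
e(t)\leq z_t(\pi)=\frac tT\pi+\Big(1-\frac tT\Big)TG(\pi)\leq\pi .
$$

Let $T\geq T_c$. We have $z_t(\omega_*)=\omega_*$ for all $t$, and $z'_{t_*}(\omega_*)=0$. Hence $\max e=e(t_*)=\omega_*$. The function $G$ is analytic near $\omega_*$, and $z_t''=(T-t)G''>0$ there. So for $t$ near $t_*$ the minimum of $z_t$ is attained at a point $\omega(t)$ which is analytic in $t$, and
$$
\omega'(t)=-\frac{h'(\omega(t))}{z_t''(\omega(t))}<0,\qquad e'(t)=h(\omega(t)).
$$
Thus $e'(t_*)=0$ and $e''(t_*)<0$, which gives the first two estimates. For small $d>0$ the equation $z_t(\omega)=e(t)-d$ has a solution
$$
\omega=\omega(t)+\ii\sqrt{2d/z_t''(\omega(t))}+O(d)\in\mathbb{C}^+ .
$$
It is of the second kind, so $u_*+\ii\pi\rho_*=h(\omega)$ at $(t,e(t)-d)$. Since $h(\omega_*)=0$ and $h'(\omega_*)>0$, the other two estimates follow. All the data depend analytically on $T$, which gives the uniformity. Finally, $\omega_*=\pi$ at $T=T_c$, and $d\omega_*/dT=G(\omega_*)/(1-TG'(\omega_*))>0$.
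\end{proof}

We can now prove the main result on the disk.

\begin{theorem}\label{T-5.4}
Let $\nu$ be a symmetric probability measure with compact support in $(-\pi,\pi)$, and let $V_N\in\mathrm{U}(N)$ satisfy $\mu_{V_N}\to\nu$. Then $\lim_NN^{-2}\log p_T(V_N)=F_T(\delta_0,\nu)$, and
$$
F_T(\delta_0,\nu)=F_T^0(\nu)\ \text{ for }T\leq T_c,\qquad F_T(\delta_0,\nu)<F_T^0(\nu)\ \text{ for }T>T_c .
$$
The transition is of third order{\rm:} there are $c,C,\eta>0$ depending only on $\nu$ such that
$$
c\,(T-T_c)^3\leq F_T^0(\nu)-F_T(\delta_0,\nu)\leq C\,(T-T_c)^3,\qquad T_c\leq T\leq T_c+\eta .
$$
\end{theorem}
\begin{proof}
The limit exists by Theorem \ref{T-4.2}. By Lemma \ref{L-5.2} it suffices to estimate $\Delta(s,s')$, uniformly for $s$ near $0$ and $s'$ near $T$. If $T\leq T_c$, then $(\rho_*,m_*)$ is carried by $[-\pi,\pi]$ by Lemma \ref{L-5.3}. It is therefore an admissible pair on $\TT$, and $\Delta(s,s')=0$.

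Let $T>T_c$ and $\delta:=\omega_*-\pi>0$. For every admissible pair, $\Gamma=\frac{\pi^2}3\rho_*^3$ on $|x|>\pi$. Hence
$$
\Delta(s,s')\geq\frac{\pi^2}{3}\int_s^{s'}\!\!\int_\pi^\infty\rho_*^3\,dx\,dt .
$$
By Lemma \ref{L-5.3} the right-hand side is bounded below by a positive number independent of $s,s'$, which proves the strict inequality. Now let $T$ be close to $T_c$, so that $\delta\asymp T-T_c$ is small. Then $e(t)\geq\pi+\delta/2$ on a time interval of length $\asymp\sqrt\delta$. For each such $t$ the inner integral is at least a constant times $\int_0^{\delta/2}d^{3/2}\,\mathrm{d}d\asymp\delta^{5/2}$. This gives the cubic lower bound.

For the upper bound we push the protruding mass back into $[-\pi,\pi]$. By Lemma \ref{L-5.3} and the concavity of $e$, there is a constant $R$ such that $e(t)\leq\pi$ whenever $|t-t_*|\geq R\sqrt\delta$. Choose a smooth $\chi:\RR\to[0,1]$ equal to $1$ on $[-R,R]$ and supported in $[-2R,2R]$. Choose a smooth $\psi$ with $\psi(0)=1$, $\psi=0$ on $[3,\infty)$ and $-\frac12\leq\psi'\leq0$. Put
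$$
\Psi_t(x):=x-\operatorname{sgn}(x)\,\delta\,\chi\Big(\frac{t-t_*}{\sqrt\delta}\Big)\,\psi\Big(\frac{e(t)-|x|}{\delta}\Big).
$$
For small $\delta$ this is a smooth family of odd diffeomorphisms of $\RR$ with $\frac12\leq\Psi_t'\leq1$. It maps $\operatorname{supp}\nu_t$ into $[-\pi,\pi]$, and it is the identity at times $s$ and $s'$. The image of $\nu_t$ under $\Psi_t$ therefore gives an admissible pair $(\rho,m=\rho u)$, where
$$
\rho\circ\Psi_t=\rho_*/\Psi_t',\qquad u\circ\Psi_t=\partial_t\Psi_t+\Psi_t'\,u_* .
$$
This pair agrees with $(\rho_*,m_*)$ outside the region
$$
\mathcal{R}:=\{(t,x)\,:\,|t-t_*|\leq2R\sqrt\delta,\ \ 0\leq e(t)-|x|\leq3\delta\},
$$
which has area $O(\delta^{3/2})$ and is mapped into itself. On $\mathcal{R}$ the quantities $\rho_*$, $u_*$ and $e'$ are $O(\sqrt\delta)$ by Lemma \ref{L-5.3}. Hence so are $\partial_t\Psi_t$, $\rho$ and, where $\rho>0$, also $u$. Thus $\Gamma=O(\delta^{3/2})$ on $\mathcal{R}$ and $\Gamma=0$ elsewhere, so that $\Delta(s,s')=O(\delta^3)$.
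\end{proof}

\begin{remarks}{\rm
(1) For $\nu=\delta_0$ the theorem gives $T_c=\pi^2$ and $F^0_T=\frac{T}{24}-\frac12\log T+\frac34$. These are the critical area and the weak coupling free energy of the sphere \cite{DK}.

(2) Theorems \ref{T-3.1} and \ref{T-4.2} need no symmetry. In Theorem \ref{T-5.4} the essential use of symmetry is the equality $\varphi(t,\pi)=\varphi(t,-\pi)$, which shows that nothing is gained by sending mass around the circle. We have not located the transition for non-symmetric $\nu$, and for $T>T_c$ we have no expression for $F_T(\delta_0,\nu)$ more explicit than the variational one.
}\end{remarks}

\end{document}
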